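\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\dist}{\mathrm{dist}}

\title[Free semicircular absorption]{Free semicircular absorption and isomorphisms of reduced free product $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $C^*$-algebra generated by $n$ free semicircular elements is the same for all $2\leq n\leq\infty$. More generally, a reduced free product of two separable tracial $C^*$-algebras containing Haar unitaries is unchanged when free semicircular elements are adjoined. Applications include the classification by $K$-theory of a class of reduced free products, and a torsion-free, non-free group whose reduced $C^*$-algebra is $C_r^*(\F_2)$.
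\end{abstract}
\maketitle

\section{Introduction}

Let $\cS_n$ be Voiculescu's $C^*$-algebra generated by a free semicircular family of size $n$ \cite{VDN}. It is the reduced free product of $n$ copies of $C([0,1])$ with Lebesgue measure, and its weak closure is $L(\F_n)$. Pimsner and Voiculescu distinguished the algebras $C_r^*(\F_n)$ by their $K_1$-groups \cite{PV}. In contrast, the algebras $\cS_n$ with $n\geq2$ are all simple and monotracial, with $K_0=\Z$ and $K_1=0$. The question whether they are isomorphic is the $C^*$-algebraic form of the free group factor problem.

Guionnet and Shlyakhtenko showed that small perturbations of the semicircular law, in a fixed number of variables, do not change the $C^*$-algebra \cite{GS}. Hirshberg and Phillips proved isomorphism theorems for infinite free products, including $\cS_\infty\cong\mathcal Z^{*\infty}$, where $\mathcal Z$ is the Jiang--Su algebra \cite{HP}. For von Neumann algebras, an isomorphism of the free group factors was announced by OpenAI \cite{OAI}. We settle the $C^*$-algebraic question.

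\begin{theorem}\label{thm:semicircular}
The $C^*$-algebras $\cS_n$, $2\leq n\leq\infty$, are all isomorphic.
\end{theorem}

The isomorphisms preserve the traces, so the von Neumann algebraic statement follows on taking weak closures.

Our starting point is Robert's notion of selflessness \cite{Rob25}; see also \cite{Rob26}. In the formulation of Gao, Junge, Kunnawalkam Elayavalli, Patchell and Robert \cite{GJKPR}, $(A,\tau)$ is selfless if its inclusion in Shlyakhtenko's algebra $C^*(A,s)=A*\cS_1$ is existential. For free products we obtain a much stronger property of this inclusion.

\begin{theorem}\label{thm:absorption}
Let $A_1$ and $A_2$ be separable unital $C^*$-algebras with faithful tracial states, each containing a Haar unitary. Let $A=A_1*A_2$ be their reduced free product. For $1\leq n\leq\infty$, the inclusion
$$
A\to A*\cS_n
$$
is a point-norm limit of trace preserving isomorphisms.
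\end{theorem}

Theorem \ref{thm:semicircular} is the case $A_1=A_2=\cS_1$.

Absorption leads to a classification theorem. Let $\cR$ be the class of unital sequential inductive limits of one-dimensional noncommutative CW complexes with trivial $K_1$, each equipped with a faithful tracial state. It includes the finite dimensional algebras, $C([0,1])$, $\mathcal Z$, and unital AF algebras with a faithful trace. Call a reduced free product of countably many members of $\cR$ \emph{admissible} if its factors can be divided into two families, each generating an algebra that contains a Haar unitary. This holds if two factors contain Haar unitaries, or if four factors contain unitaries of trace zero.

\begin{theorem}\label{thm:classification}
Two admissible free products $A$ and $B$ are isomorphic if and only if there is a group isomorphism $K_0(A)\to K_0(B)$ that preserves the class of the unit and the pairing with the trace.
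\end{theorem}

For example, $\mathcal Z*\mathcal Z\cong\mathcal Z^{*\infty}\cong\cS_2$. It also follows that the first $\ell^2$-Betti number of a virtually free group is not an invariant of its reduced $C^*$-algebra (Corollary \ref{cor:betti}).

Our last application concerns $C^*$-superrigidity, that is, the recovery of a group $G$ from $C_r^*(G)$. This is possible for torsion-free abelian groups and for finitely generated torsion-free $2$-step nilpotent groups \cite{ER}. It is a well-known question whether it is possible for every torsion-free group, and in particular for free groups. The answer is negative.

\begin{theorem}\label{thm:groups}
There is a nontrivial countable perfect locally free group $\Lambda$ with $C_r^*(\Lambda)\cong\cS_2$. For $2\leq n\leq\infty$, the group $\F_n*\Lambda$ is torsion-free and not free, and
$$
C_r^*(\F_n*\Lambda)\cong C_r^*(\F_n).
$$
\end{theorem}

We make approximations in the correspondence $A\otimes_\tau A$, and then convert them into norm approximations in $C^*(A,s)$ through the Toeplitz relation $\ell^*a\ell=\tau(a)$, which is also used in \cite{GJKPR}. We apply this to vectors resembling the real vectors $\sum_g h(g)\,g\otimes g^{-1}$ of \cite[Corollary 5.7]{GJKPR}. The corresponding semicircular elements generate flows on $C^*(A,s)$.

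The plan of using a trace preserving flow that barely moves the generators but moves a long word, by approximately inverting a Fox derivative in $\ell^2$, is due to \cite{OAI}. Lemmas \ref{lem:word} and \ref{lem:unitary} are versions of that device. (We describe \cite{OAI} from memory, and use none of its results.) That argument takes a Borel logarithm of a Haar unitary, and $K_1$ prevents it from working in norm. The new ingredient here is a flow that also moves $s$. Modulo $A$, it damps $s$ slightly, and repeating it with longer and longer words brings $s$ close to $A$ in norm.

\subsection*{Organization of the paper} Section \ref{sec:prelim} contains the basic norm estimate and the intertwining arguments. We construct the flows in Section \ref{sec:flows}, and prove Theorem \ref{thm:absorption} in Section \ref{sec:absorption}. Section \ref{sec:classification} treats classification, and Section \ref{sec:groups} treats group $C^*$-algebras.

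\section{Preliminaries}\label{sec:prelim}

Apart from the auxiliary Toeplitz and von Neumann algebras, every $C^*$-algebra below is separable and unital, and carries a distinguished faithful tracial state $\tau$. Embeddings, isomorphisms and automorphisms preserve units and traces. Free products are reduced.

A trace preserving $*$-homomorphism defined on a dense $*$-subalgebra is isometric, because
\begin{equation}\label{eq:norm}
\|x\|=\lim_k\tau((x^*x)^k)^{1/2k}.
\end{equation}
In particular, embeddings with freely independent ranges combine to an embedding of the free product.

\subsection{The algebra $C^*(A,s)$}
Let $\ell$ be the creation operator of $1\otimes1$ in the Toeplitz--Pimsner algebra of $A\otimes_\tau A$, and put $s=\ell+\ell^*$. Then $\ell^*a\ell=\tau(a)$ for $a\in A$. Moreover, $C^*(A,s)=A*\cS_1$, with $s$ a standard semicircular element; see \cite{Shl} and \cite[Lemma 7.2]{GJKPR}.

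\begin{lemma}\label{lem:toeplitz}
Let $(x_k)$ and $(y_k)$ be finite families of unitaries in $A$, each orthonormal in $L^2(A,\tau)$. For all scalars $c_k$,
$$
\Big\|\sum_k c_kx_ksy_k\Big\|\leq2\Big(\sum_k|c_k|^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
The sum is $V+W^*$, where $V=\sum c_kx_k\ell y_k$ and $W=\sum\bar c_ky_k^*\ell x_k^*$. The Toeplitz relation gives $V^*V=W^*W=\sum|c_k|^2$.
\end{proof}

\subsection{Near isomorphisms}

\begin{definition}
An embedding is a near isomorphism if it is a point-norm limit of isomorphisms.
\end{definition}

Near isomorphisms are closed under composition and point-norm limits. We need the following forms of Elliott's intertwining argument.

\begin{lemma}\label{lem:criterion}
Let $A\subseteq M$. Suppose that there are automorphisms $\beta_n$ of $M$ with $\beta_n(a)\to a$ for all $a\in A$ and $\dist(\beta_n(x),A)\to0$ for all $x\in M$. Then the inclusion is a near isomorphism.
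\end{lemma}

\begin{proof}
Fix $\epsilon>0$, a finite set $F_1\subset A$, and dense sequences $(a_j)$ in $A$ and $(x_j)$ in $M$. Put $\theta_0=\mathrm{id}$. Given $\theta_{k-1}$ and $F_k$, choose $\beta$ among the $\beta_n$, and $a_{k,1},\dots,a_{k,k}\in A$, such that
$$
\|\beta(a)-a\|<2^{-k}\epsilon\quad(a\in F_k),\qquad
\|\beta\theta_{k-1}^{-1}(x_j)-a_{k,j}\|<2^{-k}\quad(j\leq k).
$$
Set $\theta_k=\theta_{k-1}\beta^{-1}$ and $F_{k+1}=F_k\cup\{a_k,a_{k,1},\dots,a_{k,k}\}$. The maps $\theta_k|_A$ converge pointwise to an embedding $\theta$, which is within $\epsilon$ of the inclusion on $F_1$. Since $\|\theta(a_{k,j})-x_j\|\leq2^{-k}(1+\epsilon)$, it is surjective.
\end{proof}

\begin{lemma}\label{lem:limits}
Let $N=\varinjlim(N_k,\iota_k)$, where the $\iota_k$ are embeddings.
\begin{enumerate}[(i)]
\item If $\iota_k$ lies in the point-norm closure of a set $\mathcal E_k$ of embeddings for each $k$, then $N\cong\varinjlim(N_k,\theta_k)$ for some $\theta_k\in\mathcal E_k$.
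\item If each $\iota_k$ is a near isomorphism, then so is $N_1\to N$.
\end{enumerate}
In particular, if $\Phi\colon A\to B$ and $\Psi\colon B\to A$ are embeddings such that $\Psi\Phi$ and $\Phi\Psi$ are near isomorphisms, then $A\cong B$.
\end{lemma}

\begin{proof}
View each $N_j$ inside $N$, choose a dense sequence $(x_{j,i})_i$ in it, and fix $\epsilon>0$. Inductively choose $\theta_k\in\mathcal E_k$ within $2^{-k}\epsilon$ of the inclusion on a finite set $F_k\subset N_k$. Take $F_k$ to contain $\theta_{k-1}(F_{k-1})$, as well as $x_{j,i}$ and $\theta_{k-1}\cdots\theta_j(x_{j,i})$ for all $i,j\leq k$.

The limits $\Theta_j=\lim_k\theta_k\cdots\theta_j$ then exist pointwise and define an embedding $\varinjlim(N_k,\theta_k)\to N$. It is surjective, since $\|\Theta_k(x)-x\|\leq2^{1-k}\epsilon$ for $x\in F_k$. This proves (i). If the $\theta_k$ are isomorphisms, then so is $\Theta_1$. As $F_1$ may contain any given finite set, (ii) follows.

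For the last assertion, (ii) shows that the limit of $A\to B\to A\to\cdots$ is isomorphic to both $A$ and $B$.
\end{proof}

\section{Trace preserving flows on $C^*(A,s)$}\label{sec:flows}

In this section and the next, $A=A_1*A_2$ is as in Theorem \ref{thm:absorption}, and $M=C^*(A,s)$. Let $\cM\subset M$ be the $*$-algebra generated by $A_1$, $A_2$ and $s$. It is the algebraic free product of $A_1$, $A_2$ and $\C[s]$. Hence any $H,b\in\cM$ determine a derivation $\delta=\delta_{H,b}$ of $\cM$ by
$$
\delta(a)=i[H,a]\quad(a\in A_1),\qquad \delta|_{A_2}=0,\qquad\delta(s)=b.
$$
It is linear in $(H,b)$, and it is a $*$-derivation when $H$ and $b$ are selfadjoint. The next lemma is a variant of Voiculescu's exponentiation of trace preserving vector fields \cite{Voi02}.

\begin{lemma}\label{lem:flow}
Suppose that $H,b$ are selfadjoint and $\tau\circ\delta=0$. Then there is a one-parameter automorphism group $(\alpha_t)$ of $M$ such that $\frac{d}{dt}\alpha_t(x)=\alpha_t(\delta x)$ in norm for all $x\in\cM$. The same holds if the generator $s$ is omitted throughout.
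\end{lemma}

\begin{proof}
Call $s/2$ and the contractions in $A_1\cup A_2$ letters. There are $C,L\geq1$ such that $\delta$ maps each letter to a linear combination of products of at most $L+1$ letters, with coefficients of total modulus at most $C$. By the Leibniz rule, a product $x$ of $m$ letters satisfies
$$
\|\delta^nx\|\leq C^nm(m+L)\cdots(m+(n-1)L).
$$
Thus $\alpha_t(x)=\sum_nt^n\delta^n(x)/n!$ converges absolutely for all $x\in\cM$ and $|t|<1/CL$.

The map $\alpha_t\colon\cM\to M$ is a trace preserving $*$-homomorphism. By \eqref{eq:norm}, it extends to an embedding of $M$ in itself. Absolute convergence gives $\alpha_t\alpha_{t'}=\alpha_{t+t'}$ when $|t|+|t'|<1/CL$. So $\alpha_t$ is invertible for small $t$, and this local group extends to $\R$. The derivative formula holds at $t=0$, and hence everywhere.
\end{proof}

We next find pairs $(H,b)$ with $\tau\circ\delta_{H,b}=0$. Give $\cM\otimes\cM$ the bimodule structure $p(x\otimes y)q=px\otimes yq$, and write $(x\otimes y)\#H=xHy$. Define derivations $\partial,\partial_s\colon\cM\to\cM\otimes\cM$ by
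$$
\partial a=1\otimes a-a\otimes1\quad(a\in A_1),\qquad\partial_s s=1\otimes1,
$$
each vanishing on the other two free factors. Then $\delta_{H,b}(x)=i\,\partial x\#H+\partial_sx\#b$. Let $D$ and $D_s$ be the compositions of $\partial$ and $\partial_s$ with $x\otimes y\mapsto yx$. Thus
\begin{equation}\label{eq:cyclic}
\tau(\delta_{H,b}(x))=i\tau(H\,Dx)+\tau(b\,D_sx).
\end{equation}

For $x\in\cM$ we have
\begin{equation}\label{eq:SD}
\tau(sx)=(\tau\otimes\tau)(\partial_sx),\qquad(\tau\otimes\tau)(\partial x)=0,\qquad\partial_sDx=\mathrm{flip}(\partial D_sx).
\end{equation}
The first identity is the usual integration by parts formula for a semicircular element free from $A$. The second comes from \cite{Voi99}. It suffices to check it on reduced words, that is, alternating products of centered elements, and there every term has as a factor the trace of a nonempty reduced word.

For the third identity, let $x$ be a monomial. Both sides are sums over a choice of a letter $a\in A_1$ and an occurrence of $s$. Write $x$ cyclically as $ax_1sx_2$, and write $\partial a=\sum a'\otimes a''$. This choice contributes $\sum a''x_1\otimes x_2a'$ to $\partial_sDx$ and $\sum x_2a'\otimes a''x_1$ to $\partial D_sx$.

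Fix Haar unitaries $u\in A_1$ and $v\in A_2$. They generate a free group $G$, whose elements are orthonormal in $L^2(A,\tau)$. Let $d\colon G\to\Z[G]\subset A$ be the cocycle given by
$$
d(gg')=d(g)+g\,d(g'),\qquad d(u)=1-u,\qquad d(v)=0.
$$
Write $\eta(k)$ for the coefficient of $k\in G$ in $\eta\in\C[G]$. Then
\begin{equation}\label{eq:fox}
\partial g=\sum_{k\in G}d(g)(k)\;k\otimes k^{-1}g\qquad(g\in G),
\end{equation}
since both sides obey the Leibniz rule and agree on $u$ and $v$. Put $\chi(g)=\tau(d(g))$.

\begin{lemma}\label{lem:divergence}
Let $p,q\in G$, $H=psq$ and $b=i(\chi(p)-\chi(q^{-1}))\,qp$. Then $\tau\circ\delta_{H,b}=0$.
\end{lemma}

\begin{proof}
Let $x\in\cM$ and $y=D_sx$. By \eqref{eq:SD} and traciality,
$$
\tau(H\,Dx)=\tau(s\,q(Dx)p)=(\tau\otimes\tau)(q(\partial_sDx)p)=(\tau\otimes\tau)(p(\partial y)q).
$$
By \eqref{eq:fox} and the identity $d(q^{-1})=-q^{-1}d(q)$,
\begin{align*}
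(\tau\otimes\tau)((\partial p)yq)&=\chi(p)\tau(pyq),\\
(\tau\otimes\tau)(py(\partial q))&=d(q)(q)\,\tau(pyq)=-\chi(q^{-1})\tau(pyq).
\end{align*}
These three quantities add up to $(\tau\otimes\tau)(\partial(pyq))=0$. Hence $i\tau(H\,Dx)=-\tau(by)$, and \eqref{eq:cyclic} applies.
\end{proof}

For $w\in G$ and $\eta\in\R[G]$, consider the selfadjoint element
$$
Y_w(\eta)=\sum_g\eta(g)\,g(ws+sw^*)g^{-1}.
$$
Lemma \ref{lem:toeplitz} gives
\begin{equation}\label{eq:Y}
\|Y_w(\eta)\|\leq4\|\eta\|_2.
\end{equation}

\begin{proposition}\label{prop:field}
Let $w\in G$ and $h\in\R[G]$. Put
$$
\kappa=\tau(d(w)h),\qquad H=Y_w(h),\qquad b=i\kappa(w-w^*).
$$
Then $H$ and $b$ are selfadjoint, $\delta=\delta_{H,b}$ satisfies $\tau\circ\delta=0$, and
$$
\delta(w)=i\,Y_w(d(w)h)\,w.
$$
\end{proposition}

\begin{proof}
Selfadjointness holds because $h$ and $\kappa$ are real. Apply Lemma \ref{lem:divergence} to $(p,q)=(gw,g^{-1})$ and to $(p,q)=(g,(gw)^{-1})$. As $\chi(gw)-\chi(g)=\tau(g\,d(w))$, the two resulting values of $b$ add up to $i\tau(g\,d(w))(w-w^*)$. Multiplying by $h(g)$ and summing over $g$ gives $\tau\circ\delta=0$. Finally, \eqref{eq:fox} yields
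\[
\delta(w)=i\sum_kd(w)(k)\,kHk^{-1}w=i\,Y_w(d(w)h)\,w.\qedhere
\]
\end{proof}

\section{Absorption of free semicircular elements}\label{sec:absorption}

We want $h$ to be small while $d(w)h$ is close to $1$. This requires $d(w)$ to be large in measure. A related phenomenon underlies \cite{PoV}.

\begin{lemma}\label{lem:word}
Let $\epsilon>0$ and let $E\subset G$ be finite. There are $w\in G$ and $h\in\R[G]$ such that
$$
w^{\pm1},w^{\pm2}\notin E,\qquad\|h\|_2<\epsilon,\qquad\|d(w)h-1\|_2<\epsilon.
$$
\end{lemma}

\begin{proof}
For an integer $K\geq2$, put $p_0=1$, $p_j=p_{j-1}uv^{K^j}$ and $w=p_K$. This is a positive word, so the first condition holds for large $K$. The cocycle identity gives
$$
d(w)=\Sigma(1-u),\qquad\text{where }\Sigma=\sum_{j=0}^{K-1}p_j.
$$

\emph{The distribution of $\Sigma^*\Sigma$.} Fix $r$ and let $K>r$. The moment $\tau((\Sigma^*\Sigma)^r)$ counts the solutions of
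\begin{equation}\label{eq:relation}
p_{j_1}^{-1}p_{j_2}\cdots p_{j_{2r-1}}^{-1}p_{j_{2r}}=1,\qquad0\leq j_1,\dots,j_{2r}<K.
\end{equation}
The exponent sum of $v$ in $p_j$ is $K+\dots+K^j$. Comparing digits in base $K$, we see that in any solution the indices in odd positions form the same multiset as those in even positions. Discarding $O_r(K^{r-1})$ tuples, we may assume that this multiset is a set $J$ of $r$ distinct integers, no two of them consecutive.

For successive members $j<j'$ of $J$, consider
$$
p_j^{-1}p_{j'}=uv^{K^{j+1}}\cdots uv^{K^{j'}}.
$$
Each of these words has at least two $v$-syllables, and different words have no exponent of $v$ in common. If $t\neq t'$ are two of them, then at the junction of $t(t')^{-1}$ or of $t^{-1}t'$, two $v$-syllables merge into a nontrivial power of $v$. At a junction of two factors with the same sign nothing cancels. These words therefore freely generate a free group.

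It follows that, for indices in $J$, \eqref{eq:relation} holds exactly when it holds with the $p_j$ replaced by free generators. This happens exactly when the pairing of equal indices is noncrossing. Hence $K^{-r}\tau((\Sigma^*\Sigma)^r)$ tends to the $r$th Catalan number as $K\to\infty$. So the distribution of $\Sigma^*\Sigma/K$ converges weakly to the free Poisson law of parameter $1$, which has no atoms. Consequently, for each fixed $R>0$, the projection $e=1_{[R,\infty)}(|\Sigma|)\in L(G)$ has trace tending to $1$.

\emph{The choice of $h$.} Choose $\rho>0$ such that $f=1_{[\rho,2]}(|1-u|)$ has trace greater than $1-\epsilon^2/2$. Choose $R$ with $R\rho>1/\epsilon$, and then $K$ so large that $\tau(e)>1-\epsilon^2/2$.

Write $\Delta=d(w)$. The subspace
$$
f\ell^2(G)\cap\ker\big((1-e)(1-u)\big)
$$
has von Neumann dimension greater than $1-\epsilon^2$, and $\|\Delta\xi\|\geq R\rho\|\xi\|$ on it. Thus $1_{[0,R\rho)}(|\Delta|)$ has trace less than $\epsilon^2$. Since $|\Delta|$ and $|\Delta^*|$ have the same distribution, the projection $q=1_{[R\rho,\infty)}(|\Delta^*|)$ satisfies $\|1-q\|_2<\epsilon$.

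The element $h_0=\Delta^*(\Delta\Delta^*)^{-1}q$ of $L(G)$ has norm less than $\epsilon$, and $\Delta h_0=q$. Regard $h_0$ as a vector in $\ell^2(G)$. Since $\Delta$ is bounded and has real coefficients, we obtain $h$ by taking the real parts of the coefficients of $h_0$ and truncating to a large finite set.
\end{proof}

Fix $0<t\leq1/2$. For $w\in G$, define
$$
L_w(x)=(1-t^2)x-\frac{t^2}{2}(wxw+w^*xw^*),\qquad x\in M.
$$
This is a linear contraction of $M$ that maps $A$ into $A$.

\begin{proposition}\label{prop:step}
Let $F\subset A$ and $E\subset G$ be finite, and let $\gamma>0$. There are an automorphism $\alpha$ of $M$, an element $w\in G$ with $w^{\pm1},w^{\pm2}\notin E$, and $c\in A$, such that
$$
\|\alpha(a)-a\|<\gamma\quad(a\in F),\qquad\|\alpha(s)-L_w(s)-c\|\leq26t^3.
$$
\end{proposition}

\begin{proof}
Let $0<\epsilon\leq t$, and take $w,h$ from Lemma \ref{lem:word}. Let $\delta$ be the derivation of Proposition \ref{prop:field}, let $(\alpha_r)$ be its flow, and put $\alpha=\alpha_t$.

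By \eqref{eq:Y}, $\|H\|\leq4\epsilon$. So $\|\alpha(a)-a\|\leq8t\epsilon\|a\|$ for $a\in A_1$, while $\alpha$ fixes $A_2$. As these algebras generate $A$, the first estimate holds once $\epsilon$ is small enough in terms of $F$ and $\gamma$.

We have $|\kappa-1|<\epsilon$ and, by \eqref{eq:Y} again,
$$
\delta(w)=i(wsw+s)+y,\qquad\|y\|\leq4\epsilon.
$$
In particular, $\|\delta(w)\|\leq8$ and $\|\delta(s)\|\leq4$. Put $Q=2s+wsw+w^*sw^*$. Then $\|Q\|\leq8$, and the Leibniz rule gives $\|\delta(Q)\|\leq80$. Moreover,
$$
\delta^2(s)=i\kappa(\delta(w)-\delta(w)^*)=-\kappa Q+i\kappa(y-y^*),
$$
so $\|\delta^2(s)+Q\|\leq24\epsilon$. It follows that $\|\alpha_r(\delta^2s)+Q\|\leq24\epsilon+80r$ for $r\geq0$. By Taylor's formula,
$$
\Big\|\alpha_t(s)-s-t\delta(s)+\frac{t^2}2Q\Big\|\leq\int_0^t(t-r)(24\epsilon+80r)\,dr\leq26t^3.
$$
Since $s-\frac{t^2}{2}Q=L_w(s)$ and $\delta(s)\in A$, we may take $c=t\delta(s)$.
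\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:absorption}]
Fix a finite set $F\subset A$, a number $0<t\leq1/2$, and an integer $m\geq1$. We construct automorphisms $\beta_k$ of $M$ and elements $w_k\in G$, $a_k\in A$, for $k\leq m$. Writing $T_k=L_{w_1}\circ\dots\circ L_{w_k}$, we require that
\begin{enumerate}[(1)]
\item $\|\beta_k(a)-a\|\leq kt^3$ for $a\in F$;
\item $\|\beta_k(s)-T_k(s)-a_k\|\leq27kt^3$;
\item the elements $x_e=w_1^{e_1}\cdots w_k^{e_k}$, for $e\in\{-1,0,1\}^k$, are pairwise distinct, and so are the elements $y_e=w_k^{e_k}\cdots w_1^{e_1}$.
\end{enumerate}

Start with $\beta_0=T_0=\mathrm{id}$ and $a_0=0$. Given stage $k$, apply Proposition \ref{prop:step} with $E$ the set of all $x_e^{-1}x_{e'}$ and $y_ey_{e'}^{-1}$, and with the finite set $F\cup\{a_k,w_1,\dots,w_k\}$. Take $\gamma\leq t^3$ so small that the resulting $\alpha$ must satisfy
$$
\|\alpha(T_k(s)+a_k)-T_k(\alpha(s))-a_k\|\leq t^3.
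$$
Set $\beta_{k+1}=\alpha\beta_k$, $w_{k+1}=w$ and $a_{k+1}=a_k+T_k(c)$. Then (1) is clear, (2) holds because $T_k$ is a contraction, and (3) holds by the choice of $E$.

Now $T_m(s)=\sum_ec_e\,x_esy_e$, where $c_e$ is a product with a factor $1-t^2$ for each zero entry of $e$ and a factor $-t^2/2$ for each nonzero entry. By (3) and Lemma \ref{lem:toeplitz},
$$
\|T_m(s)\|\leq2\Big((1-t^2)^2+\frac{t^4}{2}\Big)^{m/2}\leq2(1-t^2)^{m/2}.
$$
Therefore
$$
\dist(\beta_m(s),A)\leq2\exp(-mt^2/2)+27mt^3.
$$
Take $m=\lceil t^{-5/2}\rceil$. As $t\to0$, both this bound and the bound in (1) tend to zero.

By separability, there is thus a sequence of automorphisms $\beta^{(j)}$ of $M$ that converges to the identity pointwise on $A$ and satisfies $\dist(\beta^{(j)}(s),A)\to0$. The elements $x\in M$ with $\dist(\beta^{(j)}(x),A)\to0$ form a $C^*$-subalgebra containing $A$ and $s$, which is therefore $M$. By Lemma \ref{lem:criterion}, $A\to A*\cS_1$ is a near isomorphism.

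The algebra $A*\cS_k=A_1*(A_2*\cS_k)$ again satisfies the hypotheses of the theorem. Hence every inclusion $A*\cS_k\to A*\cS_{k+1}$ is a near isomorphism. Composition gives the result for finite $n$, and Lemma \ref{lem:limits} (ii) gives it for $n=\infty$.
\end{proof}

\section{Classification of reduced free products}\label{sec:classification}

Write $I=C([0,1])$, with Lebesgue measure. The semicircular distribution function identifies $I$ with $\cS_1$. The function $t\mapsto e^{2\pi it}$ is a Haar unitary, and lies in the identity component $U_0(I)$ of the unitary group.

\begin{lemma}\label{lem:unitary}
Let $z\in C$ be a Haar unitary, and let $y\in U_0(P)$. There are $\lambda\in\T$ and automorphisms $\alpha_n$ of $C*P$ that fix $P$ pointwise, such that $\alpha_n(z)\to\lambda yz$ and each $\alpha_n(z)$ is unitarily equivalent to $z$.
\end{lemma}

\begin{proof}
Up to a scalar, $y$ is a product of unitaries $e^{ia}$ with $a\in P$ selfadjoint and $\tau(a)=0$. By composing automorphisms, we may assume that $y=e^{ia}$. We use the notation of Section \ref{sec:flows} with $A_1=C$, $A_2=P$ and no generator $s$. Let $\delta$ be the derivation associated with
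$$
H=\sum_{j=0}^{n-1}\Big(1-\frac jn\Big)z^jaz^{-j}.
$$

We claim that $\tau\circ\delta=0$. The map $D$ vanishes on $C$, on $P$ and on commutators. By \eqref{eq:cyclic}, it therefore suffices to show that $\tau(H\,Dx)=0$ for reduced words $x$ of positive even length. In this case $Dx$ is a signed sum of reduced words $W$ of the same length.

Let $j\neq0$. If $W$ ends in $P$, then $z^{-j}Wz^j$ is a combination of reduced words ending in $z^j$. Otherwise $W$ begins in $P$, and $z^{-j}Wz^j$ is a combination of reduced words beginning with $z^{-j}$. In both cases it is orthogonal to $P$, as is $W$ itself. Thus $\tau(HW)=0$, which proves the claim.

Let $(\sigma_t)$ be the flow given by Lemma \ref{lem:flow}, whose proof does not use Haar unitaries. It fixes $P$. We have
$$
\delta(z)=i\Big(a-\frac1n\sum_{j=1}^nz^jaz^{-j}\Big)z.
$$
The elements $z^jaz^{-j}$ are free and centered. By Voiculescu's inequality \cite{Voi98}, their sum has norm at most $(1+2\sqrt n)\|a\|$. Differentiating $e^{-ita}\sigma_t(z)$, we get $\|\sigma_1(z)-e^{ia}z\|\leq3\|a\|/\sqrt n$.

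Finally, the solution of $U_t'=i\sigma_t(H)U_t$, $U_0=1$, is unitary, and $U_t^*\sigma_t(z)U_t$ is constant. So we may take $\alpha_n=\sigma_1$.
\end{proof}

We use the following known results.
\begin{enumerate}[(a)]
\item Every algebra $N\cong P*\cS_\infty$ is selfless; see \cite{Rob25} and \cite[Theorem 1.3 (iv)]{GJKPR}. Hence it is simple, has stable rank one and strict comparison, and $\tau$ is its only normalized quasitrace \cite{Rob25}. Its Cuntz semigroup is then $V(N)\sqcup(0,\infty]$; see \cite[Section 6.3]{Rob12}. Here $V(N)$ consists of $0$ and the classes in $K_0(N)$ of positive trace, and a noncompact class is identified with its rank $d_\tau$. For $x\in V(N)$ and $r\in(0,\infty]$, we have $x+r=\tau(x)+r$. Also, $r\leq x$ if and only if $r\leq\tau(x)$, and $x\leq r$ if and only if $\tau(x)<r$.
\item If $C\in\cR$ and $N$ has stable rank one, then every $\Cu$-morphism $\Cu(C)\to\Cu(N)$ preserving $[1]$ is induced by a unital $*$-homomorphism, which is unique up to approximate unitary equivalence \cite[Theorems 1.0.1 and 3.2.2]{Rob12}.
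\item A free product of algebras $A_i\in\cR$ has $K_1=0$. Its $K_0$-group is $\bigoplus_iK_0(A_i)$ with the classes of the units identified \cite{Ger,FG}.
\item In an algebra of stable rank one, a unitary with trivial $K_1$-class lies in $U_0$ \cite{Rie}.
\end{enumerate}
By Theorem \ref{thm:absorption}, (a) applies to all admissible free products and to $C_r^*(\F_2)$.

\begin{lemma}\label{lem:embeddings}
Let $C\in\cR$, and let $N$ be as in (a). Every homomorphism $\kappa\colon K_0(C)\to K_0(N)$ that preserves the unit class and the trace is induced by an embedding. This embedding is unique up to approximate unitary equivalence.
\end{lemma}

\begin{proof}
Both algebras are stably finite. So the class of a positive element $a$ in the stabilization is compact exactly when $0$ is not an accumulation point of its spectrum, and it is then the class of a projection. Hence any embedding that induces $\kappa$ induces the following map on Cuntz semigroups:
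$$
\omega[a]=\begin{cases}\kappa[a]\in V(N)&\text{if $[a]$ is compact},\\ d_\tau(a)\in(0,\infty]&\text{otherwise}.\end{cases}
$$
Conversely, a unital $*$-homomorphism that induces $\omega$ preserves the trace and induces $\kappa$. By (b), it remains to show that $\omega$ is a $\Cu$-morphism.

It is additive, since a sum is compact exactly when both summands are. Suppose that $[a]\leq[b]$. If $[a]$ is compact, then it is a summand of $[b]$, so $\omega[a]\leq\omega[b]$. Otherwise the same inequality follows from $d_\tau(a)\leq d_\tau(b)$.

If $[a]$ is noncompact, then faithfulness of $\tau$ gives $d_\tau((a-\epsilon)_+)<d_\tau(a)$ for $\epsilon>0$. Thus $\omega[(a-\epsilon)_+]\ll\omega[a]$, and these elements have supremum $\omega[a]$. The same is trivially true for compact $[a]$. Hence $\omega$ preserves $\ll$ and suprema of increasing sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
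Necessity follows from uniqueness of the trace. Conversely, let $\kappa\colon K_0(A)\to K_0(B)$ be as in the statement, and denote the free factors by $A_i$ and $B_j$. Let $I_1,I_2,\dots$ be copies of $I$, with Haar unitaries $z_k\in I_k$ as above. By Theorem \ref{thm:absorption}, it suffices to show that
$$
\hat A=A*I_1*I_2*\cdots\qquad\text{and}\qquad\hat B=B*I_1*I_2*\cdots
$$
are isomorphic.

Lemma \ref{lem:embeddings} gives embeddings $\phi_i\colon A_i\to B$ and $\psi_j\colon B_j\to A$ whose maps on $K_0$ are those determined by $\kappa$ and $\kappa^{-1}$. The algebras $z_{2i-1}Bz_{2i-1}^*$ and $I_{2k}$ form a free family in $\hat B$. Hence there is an embedding $\Phi\colon\hat A\to\hat B$ that maps $I_k$ identically onto $I_{2k}$ and satisfies
$$
\Phi(a)=z_{2i-1}\phi_i(a)z_{2i-1}^*\qquad(a\in A_i).
$$
Define $\Psi\colon\hat B\to\hat A$ in the same way. By symmetry and Lemma \ref{lem:limits}, we need only show that $\Psi\Phi$ is a near isomorphism.

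Put $P=A*I_1*I_3*I_5*\cdots$, which contains $\Psi(B)$. The map $\Psi\Phi$ sends $I_k$ identically onto $I_{4k}$, and
$$
\Psi\Phi(a)=z_{4i-2}\,\Psi\phi_i(a)\,z_{4i-2}^*\qquad(a\in A_i).
$$
By (c), $\Psi\phi_i\colon A_i\to P$ agrees on $K_0$ with the inclusion.

Fix $r$, and fix finite subsets of those $A_i$ with $i\leq r$. By Lemma \ref{lem:embeddings}, on these sets $\Psi\phi_i$ is as close as we wish to $a\mapsto y_iay_i^*$, for some unitary $y_i\in P$. By (c) and (d), $y_i\in U_0(P)$.

Apply Lemma \ref{lem:unitary} to $z_{4i-2}^*$ and $y_i^*$ in $I_{4i-2}*P$, and extend the resulting automorphisms by the identity on the remaining free factors. Composing over $i\leq r$, we obtain an automorphism $\alpha$ of $\hat A$ that fixes $P$ and every $I_{4k}$, and sends $z_{4i-2}$ as close as we wish to a unimodular multiple of $z_{4i-2}y_i$.

Let $\beta$ be the automorphism of $\hat A$ that conjugates $A_i$ by $z_{4i-2}$ for $i\leq r$ and fixes the other factors. Let $\rho$ be an automorphism that fixes $A$ and permutes the $I_k$, sending $I_k$ to $I_{4k}$ for $k\leq r$. Then $\alpha\beta\rho$ agrees with $\Psi\Phi$ on $I_1,\dots,I_r$ and approximates it on the chosen finite sets. Since the $A_i$ and the $I_k$ generate $\hat A$, the proof is complete.
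\end{proof}

The algebra $\mathcal Z$ contains a copy of $I$ \cite[Theorem 2.1]{Ror}, and $K_0(\mathcal Z)=\Z[1]$. Hence $\mathcal Z^{*n}\cong\cS_2$ for $2\leq n\leq\infty$.

\section{Reduced group $C^*$-algebras}\label{sec:groups}

\begin{corollary}\label{cor:betti}
The groups $(\Z/4)^{*4}$ and $(\Z/4)*(\Z/2)^{*9}$ have isomorphic reduced $C^*$-algebras. Their first $\ell^2$-Betti numbers are $2$ and $17/4$.
\end{corollary}

\begin{proof}
Both algebras are admissible. By (c), the first $K_0$-group has a basis consisting of $[1]$ and twelve classes of trace $1/4$. The second has a basis consisting of $[1]$, three classes $e_i$ of trace $1/4$, and nine classes $f_j$ of trace $1/2$. Replace each $f_j$ by $f_j-e_1$ and apply Theorem \ref{thm:classification}. For the last assertion, recall that a free product of finite groups $G_1,\dots,G_n$ as above has first $\ell^2$-Betti number $n-1-\sum_i|G_i|^{-1}$.
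\end{proof}

To treat torsion-free groups, we show that a commutator of free generators has approximate logarithms with uniform distribution. Let $z\in I$ be the Haar unitary $t\mapsto e^{2\pi it}$.

\begin{lemma}\label{lem:commutator}
Let $A=C_r^*(\F_2)$, and let $c\in A$ be the commutator of the two generators. There are $\lambda\in\T$ and embeddings $\nu_n\colon I\to A$ with $\nu_n(\lambda z)\to c$.
\end{lemma}

\begin{proof}
The element $c$ is a Haar unitary, and $c\in U_0(A)$ by (d). Lemma \ref{lem:unitary}, applied in $I*A$, shows that $z$ is approximately unitarily equivalent to a scalar multiple of $cz$. Applied in the subalgebra $C^*(c)*I$, with the roles reversed, it shows that $c$ is approximately unitarily equivalent to a scalar multiple of $zc=z(cz)z^*$. So there are $\lambda\in\T$ and unitaries $U_n\in A*I$ with $\lambda U_nzU_n^*\to c$.

By Theorem \ref{thm:absorption}, there are isomorphisms $\theta_n\colon A\to A*I$ with $\theta_n(c)\to c$. Put $\nu_n(f)=\theta_n^{-1}(U_nfU_n^*)$.
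\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Let $\Lambda_k$ be the free group on generators $x_\sigma$, $\sigma\in\{0,1\}^k$. The rule $x_\sigma\mapsto[x_{\sigma0},x_{\sigma1}]$ embeds $\Lambda_k$ in $\Lambda_{k+1}$. The union $\Lambda=\bigcup_{k\geq1}\Lambda_k$ is the familiar grope group. It is nontrivial, perfect and locally free, and $C_r^*(\Lambda)=\varinjlim C_r^*(\Lambda_k)$.

Let $N_k\cong\cS_{2^k}$ be the free product of copies $I_\sigma$ of $I$, for $\sigma\in\{0,1\}^k$, and let $z_\sigma\in I_\sigma$ correspond to $z$. With $\lambda$ as in Lemma \ref{lem:commutator}, define embeddings
$$
\mu_k\colon C_r^*(\Lambda_k)\to N_k,\qquad x_\sigma\mapsto\lambda z_\sigma.
$$
Consider the embeddings $\zeta\colon N_k\to C_r^*(\Lambda_{k+1})$ that are free products of embeddings $I_\sigma\to C^*(x_{\sigma0},x_{\sigma1})$. By Lemma \ref{lem:commutator}, the inclusion $C_r^*(\Lambda_k)\to C_r^*(\Lambda_{k+1})$ is a point-norm limit of maps $\zeta\mu_k$ with $\zeta$ of this form. Lemma \ref{lem:limits} (i) thus provides such embeddings $\zeta_k$ with
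$$
C_r^*(\Lambda)\cong\varinjlim(C_r^*(\Lambda_k),\zeta_k\mu_k)\cong\varinjlim(N_k,\mu_{k+1}\zeta_k).
$$

The map $\mu_{k+1}\zeta_k$ is a free product of embeddings $I_\sigma\to I_{\sigma0}*I_{\sigma1}$. By Lemma \ref{lem:embeddings}, each of these is approximately unitarily equivalent to the first factor embedding. A free product of inner automorphisms of the algebras $I_{\sigma0}*I_{\sigma1}$ is an automorphism of $N_{k+1}$. So $\mu_{k+1}\zeta_k$ is a point-norm limit of maps obtained by composing the first factor embedding $N_k\to N_k*N_k\cong N_{k+1}$ with automorphisms. By Theorem \ref{thm:absorption}, it is a near isomorphism. Lemma \ref{lem:limits} (ii) now gives $C_r^*(\Lambda)\cong N_1\cong\cS_2$.

Applying Theorem \ref{thm:absorption} to $C_r^*(\F_n)=C_r^*(\Z)*C_r^*(\F_{n-1})$, we conclude that
$$
C_r^*(\F_n*\Lambda)\cong C_r^*(\F_n)*\cS_2\cong C_r^*(\F_n).
$$
The group $\F_n*\Lambda$ is locally free, hence torsion-free. It is not free, because it has a nontrivial perfect subgroup.
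\end{proof}

\begin{thebibliography}{99}

\bibitem{ER} C. Eckhardt and S. Raum, \emph{$C^*$-superrigidity of 2-step nilpotent groups}, Adv. Math. 338 (2018).

\bibitem{FG} P. Fima and E. Germain, \emph{The $KK$-theory of amalgamated free products}, Adv. Math. 369 (2020).

\bibitem{GJKPR} D. Gao, M. Junge, S. Kunnawalkam Elayavalli, G. Patchell and L. Robert, \emph{Selfless $C^*$-correspondences, operator valued $C^*$-probability spaces and completely positive maps}, arXiv:2607.20361.

\bibitem{Ger} E. Germain, \emph{$KK$-theory of reduced free-product $C^*$-algebras}, Duke Math. J. 82 (1996).

\bibitem{GS} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. 197 (2014).

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{An isomorphism theorem for infinite reduced free products}, preprint.

\bibitem{OAI} OpenAI, preprint on the isomorphism of the free group factors, 2026 (cited from memory).

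\bibitem{PV} M. Pimsner and D. Voiculescu, \emph{$K$-groups of reduced crossed products by free groups}, J. Operator Theory 8 (1982).

\bibitem{PoV} S. Popa and S. Vaes, \emph{Vanishing of the continuous first cohomology for $\mathrm{II}_1$ factors}, Int. Math. Res. Not. (2015).

\bibitem{Rie} M. A. Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory 17 (1987).

\bibitem{Rob12} L. Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. 231 (2012).

\bibitem{Rob25} L. Robert, \emph{Selfless $C^*$-algebras}, Adv. Math. 478 (2025).

\bibitem{Rob26} L. Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{Ror} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Shl} D. Shlyakhtenko, \emph{$A$-valued semicircular systems}, J. Funct. Anal. 166 (1999).

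\bibitem{Voi98} D. Voiculescu, \emph{A strengthened asymptotic freeness result for random matrices with applications to free entropy}, Int. Math. Res. Not. (1998).

\bibitem{Voi99} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory VI}, Adv. Math. 146 (1999).

\bibitem{Voi02} D. Voiculescu, \emph{Cyclomorphy}, Int. Math. Res. Not. (2002).

\bibitem{VDN} D. Voiculescu, K. Dykema and A. Nica, \emph{Free random variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

\end{thebibliography}
\end{document}
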